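\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\newcommand\QQ{\mathbb Q}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\Gm{\mathbb G_m}
\newcommand\OO{\mathcal O}
\newcommand\one{\mathbf 1}
\newcommand\h{\mathfrak h}
\newcommand\ih{\mathfrak{ih}}
\newcommand\bb{\mathfrak b}
\newcommand\MM{\mathfrak M}
\newcommand\UU{\mathfrak U}
\newcommand\sH{\mathsf H}
\newcommand\sB{\mathsf B}
\newcommand\sP{\mathsf P}
\newcommand\sD{\mathsf D}
\newcommand\tw[1]{\langle #1\rangle}
\DeclareMathOperator\CH{CH}
\DeclareMathOperator\DM{DM}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\NS{NS}

\begin{document}

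\title{Chow motives of singular moduli spaces of sheaves on K3 surfaces via quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Chow motives of moduli spaces of semistable sheaves on a K3 surface with non-primitive Mukai vector and generic polarization. Outside O'Grady's case these spaces have no symplectic resolution. We prove that each graded piece of the free Lie algebra on their intersection motives is the Chow motive of a smooth moduli space of sheaves on an isogenous K3 surface. This holds in every positive rank and for every projective K3 surface, with no finite dimensionality assumption. If the surface has a genus one fibration, the smooth moduli spaces can be taken to be its Hilbert schemes of points. As a consequence we express the rational Chow groups of the moduli stacks through those of smooth hyperk\"ahler varieties.
\end{abstract}

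\maketitle
\tableofcontents

\section{Introduction}

Let $M_H(v)$ be the moduli space of $H$-semistable sheaves with Mukai vector $v$ on a complex projective K3 surface $S$. For primitive $v$ and generic $H$ it is a hyperk\"ahler manifold, deformation equivalent to a Hilbert scheme $S^{[n]}$. In the other cases it is usually singular. Arbarello and Sacc\`a \cite{AS} proved, for sheaves of dimension one, that its singularities are those of Nakajima quiver varieties and that its modular resolutions are variations of GIT. Both facts are now known in general \cite{BZ,Da,AS2}. Their motivation was the Hilbert scheme, where the link with quivers has led to a good understanding of cohomology and of Chow groups.

If $v$ is primitive, the singular space is related to a smooth moduli space by a semismall map, and the methods of de Cataldo and Migliorini \cite{dCM} apply. The difficult case is $v=mv_0$ with $m\ge2$ and $v_0^2>0$. Here Kaledin, Lehn and Sorger \cite{KLS} showed that there is no symplectic resolution unless $m=v_0^2=2$.

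The cohomology of these spaces has been understood only recently. Davison, Hennecart and Schlegel Mejia \cite{DHS1,DHS2} expressed the homology of the moduli stack through the \emph{BPS Lie algebra}, which is the free Lie algebra on the intersection cohomology of the spaces $M_H(kv_0)$. Davison, Hennecart, Kinjo, Schiffmann and Vasserot \cite{DHKSV} proved Toda's $\chi$-independence conjecture for one-dimensional sheaves on symplectic surfaces. It identifies BPS cohomology with the cohomology of a smooth moduli space.

Much less is known about Chow groups. B\"ulles \cite{Bu} and Floccari, Fu and Zhang \cite{FFZ} place the motives of these moduli spaces, or of their resolutions, in the tensor category generated by the motive of $S$. Motivic forms of $\chi$-independence are known for smooth moduli spaces of Higgs bundles \cite{HPL,MSY}. There are two obstacles on a K3 surface. Chow groups are not invariant under deformation, so one cannot move to a convenient surface. Moreover, the motive of $S$ is not known to be finite dimensional in the sense of Kimura, so a correspondence that is invertible in cohomology is not known to be invertible.

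To state our result we fix some notation. Coefficients are rational, $\h(Y)$ is the Chow motive of $Y$, and $\tw k$ is the Tate twist, normalized by $\h(\PP^1)=\one\oplus\one\tw{-1}$. Two K3 surfaces are \emph{isogenous} if their rational second cohomology groups are Hodge isometric. Let $v_0$ be a primitive Mukai vector of positive rank with $v_0^2>0$, let $m\ge2$, and let $H$ be generic. Write $2n_k=k^2v_0^2+2$ for the dimension of $M_H(kv_0)$. In Section \ref{notation} we define a Chow motive $\ih(M_H(kv_0))$ whose realization is intersection cohomology. We give it degree $k$, and we write $\Lie(-)_m$ for the part of degree $m$ of a free Lie algebra.

\begin{theorem}\label{intro}
There are a K3 surface $S'$ isogenous to $S$ and a smooth projective moduli space $M'_m$ of stable sheaves on $S'$, of dimension $2n_m$, with the following properties.
\begin{enumerate}
\item[(i)] There is an isomorphism of Chow motives
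\[
\Lie\Big(\bigoplus_{k\le m}\ih(M_H(kv_0))\tw{n_k}\Big)_m\ \cong\ \h(M'_m)\tw{n_m}.
\]
\item[(ii)] Put $M'_1=M_H(v_0)$. The Chow group of cycles of dimension $j+n_m-1$ on the stack of $H$-semistable sheaves with Mukai vector $mv_0$ is isomorphic to
\[
\Hom\Big(\one\tw j,\ \Sym\Big(\bigoplus_{k\le m}\bigoplus_{i\ge0}\h(M'_k)\tw{n_k-i}\Big)_m\Big).
\]
\item[(iii)] If $S$ has a genus one fibration, for instance if its Picard number is at least $5$, one can arrange that $\h(M'_m)\cong\h(S^{[n_m]})$.
\end{enumerate}
\end{theorem}

For $m=2$ and $\h=\h(M_H(v_0))$, part (i) reads
\[
\ih(M_H(2v_0))\oplus{\textstyle\bigwedge^2}\h\,\tw{1-v_0^2}\cong\h(M'_2).
\]
If also $v_0^2=2$, O'Grady's resolution $\widetilde M$ is semismall, and Lemma \ref{semismall} gives
\[
\h(\widetilde M)\oplus{\textstyle\bigwedge^2}\h\,\tw{-1}\ \cong\ \h(M'_2)\oplus\Sym^2\h\,\tw{-1}\oplus\h\tw{-3}.
\]
This is a Chow-theoretic form of the relation between OG10 and $K3^{[5]}$ found by de Cataldo, Rapagnetta and Sacc\`a \cite{dCRS}.

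We do not prove (iii) for arbitrary $S$, and we make no claim about ring structures. The proof uses neither \cite{DHKSV} nor a deformation of $S$, so it also gives an independent proof of the cohomological version of (i).

Let us describe the method. Call $\bb$ the left-hand side of (i). We show that $\bb$ is the quotient of the tautological classes by the kernel of an integration pairing, just as for a smooth moduli space. We then show that this pairing does not see the divisibility of $v$. The idea that tautological classes span BPS cohomology is from \cite{DHKSV}, where it is proved in cohomology for one-dimensional sheaves. Our way to obtain it modulo rational equivalence is to recognize $\bb$ as the part of the motive of the stack on which certain characteristic classes act nilpotently. To compute the pairing we adapt the rank reduction of Thaddeus \cite{Th} and Mochizuki \cite{Mo}. As usual in reduced theories, the wall-crossing terms vanish because of a cosection \cite{KL}.

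In \textbf{Section \ref{notation}} we realize $M_H(v)$ as a stratum of a wall-crossing contraction and define its intersection motive. \textbf{Section \ref{torsion}} proves the nilpotence just mentioned. \textbf{Section \ref{toric}} contains the local computation on quiver varieties, and \textbf{Section \ref{stack}} globalizes it. The precise form of the main theorem is in \textbf{Section \ref{statement}}, and its proof is in \textbf{Section \ref{proof}}.

\section{Notation and generalities on motives and moduli spaces}\label{notation}

\subsection{Motives}
We use the categories $\DM(Y)$ of rational motives, with their six operations and Betti realization \cite{CD,Ay}. We put $N\tw k=N(k)[2k]$ and write $\omega_Y$ for the dualizing motive. For proper maps $f:E\to Y$ and $f':E'\to Y$ one has
\begin{equation}\label{hom}
\Hom(f_*\one_E,f'_*\omega_{E'}\tw{-d})=\CH_d(E\times_YE').
\end{equation}
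We also use the Chow weight structure \cite{Bo,Heb}. The motive $f_*\one_E$ has weights $\le0$ if $f$ is proper, and $f_*\omega_E$ always has weights $\ge0$. A morphism from an object of weights $\le0$ to one of weights $\ge0$, given over an open set, extends to $Y$. Over a field, the objects of weight $0$ are the Chow motives.

The \emph{costalk} of $N$ at a point $y$ is the restriction to $y$ of the $!$-pull-back of $N$ to $\overline{\{y\}}$. The costalks of $f_*\omega_E$ are the Borel--Moore motives of the fibres. A morphism that is invertible on all costalks is invertible.

\begin{defin}
A motive on $Y$ is \emph{semismall} if it is a finite sum of objects of the following kind. Each is a retract both of $f_*\one_E\tw d$ and of $f_*\omega_E\tw{-d}$, where $f:E\to Y$ is proper, $\dim E\times_YE\le2d$, and the motives of the geometric fibres of $f$ are sums of motives $\one\tw k$.
\end{defin}

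Semismall motives have weight $0$, and their realizations are semisimple perverse sheaves. They are stable under external products, finite push-forward and restriction to open sets. A semismall motive supported on a closed subset is semismall on that subset. The next lemma is the basic observation of \cite{dCM}.

\begin{lem}\label{semismall}
Realization is fully faithful on semismall motives. If $N$ and $N'$ are semismall and $i>0$, then $\Hom(N,N'\tw{-i})=0$.
\end{lem}

\begin{proof}
Stratifying $Y$ by the dimensions of the fibres shows that $\dim E\times_YE'\le d+d'$. By \eqref{hom}, the group $\Hom(N,N'\tw{-i})$ is a retract of $\CH_{d+d'+i}(E\times_YE')$. This vanishes for $i>0$. For $i=0$ it equals the corresponding Borel--Moore homology group.
\end{proof}

Thus a perverse sheaf has at most one semismall lift. If it has one, so do its subobjects. A morphism of semismall motives with injective realization is split injective.

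\subsection{Moduli spaces}
We write $v=mv_0=(r,\beta,s)$, $n=n_m$ and $M=M_H(v)$. The polarization $H$ is \emph{generic} if every stable factor of a semistable sheaf with vector $kv_0$, $k\le m$, has its vector in $\mathbb Zv_0$.

Take $H$ very ample, and fix a finite subscheme $Z\subset S$ with $H^0(I_Z(H))=0$ and $H^1(I_Z(H))\ne0$. Twisting by a power of $H$ does not change the moduli spaces. So we may assume that $\beta^2$, $\beta\cdot H$ and $s$ are large and positive. We may also assume that $F$ and $F\otimes I_Z(H)$ have many sections and no higher cohomology, for all semistable $F$ with vector $kv_0$, $k\le m$. We put $\rho=r+s$, which is $h^0(F)$ when $k=m$.

All moduli stacks are rigidified by the scalar automorphisms, except in Theorem \ref{intro}(ii). Let $p:\MM\to M$ be the stack of semistable sheaves with vector $v$.

Let $o$ be the Mukai vector of $\OO_S[1]$, so that $(v,o)=\rho$. Consider the half-plane of Bridgeland stability conditions defined by $H$. For a large twist, the numerical wall of $v_0$ and $o$ lies in the Gieseker chamber of every $kv_0$, $k\le m$, and $\OO_S[1]$ is stable near its top (see \cite[\S6]{MS}). Fix a rational point $\sigma$ there.

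The stack of $\sigma$-semistable objects of class $kv_0+o$ has a proper good moduli space \cite{AHH}. Let $U_k$ be the locus where exactly one stable factor has a class $jv_0+o$, $j\ge0$, and the others have classes in $\mathbb Z_{>0}v_0$. It is open, because these conditions are preserved when factors are merged. We call the first factor \emph{distinguished}.

A small perturbation of $\sigma$ gives a projective morphism $h:X_k\to U_k$. Here $X_k$ parametrizes the objects whose only stable quotient of the same phase is the distinguished factor. It is smooth and symplectic. The map $h$ is birational by Theorem \ref{local} below. It contracts exactly the curves on which the Bayer--Macr\`i divisor \cite{BM1} is trivial, so $U_k$ is quasi-projective by the base point free theorem. The map $F\mapsto F\oplus\OO_S[1]$ is finite and injective. We use it to regard $M_H(kv_0)$ as a closed subset of $U_k$.

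The functor $E\mapsto R\Gamma(E\otimes I_Z(H))$ sends our sheaves, and also $\OO_S[1]$, to nonzero vector spaces in degree $0$. It therefore defines a vector bundle on $\MM$, and on the stack over an open neighbourhood $U\subset U_m$ of $M$. We denote that stack by $p:\UU\to U$, and we put $X=h^{-1}(U)$. Passing to frames, we write both $\MM$ and $\UU$ as $[R/PGL_N]$, with $R$ affine over the good moduli space.

\begin{theorem}[\cite{AS,BZ,AS2}, {\cite[\S5]{Da}}]\label{local}
Let $y=\bigoplus F_i^{\alpha_i}$ be a polystable object as above, and let $\mu$ be the moment map of its Ext-quiver for the dimension vector $\alpha$. Put $G_\alpha=\prod GL(\alpha_i)/\Gm$. \'Etale locally at $y$, the map $p$ is isomorphic to
\[
[\mu^{-1}(0)/G_\alpha]\longrightarrow\mu^{-1}(0)/\!\!/G_\alpha,
\]
and $h$ corresponds to a variation of GIT.
\end{theorem}

In our situation the Mukai pairing of the classes of any two disjoint groups of factors is at least $2$. Crawley-Boevey's criterion \cite[Theorem 1.2]{CB} then shows that $\mu^{-1}(0)$ is an integral complete intersection whose general point is simple. So $\MM$ and $\UU$ are local complete intersections, of dimensions $2n$ and $2(n+\rho-1)$. The maps $h$ are semismall. Their fibres are central fibres of smooth Nakajima varieties, with the distinguished vertex as framing.

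\begin{lem}\label{tate}
The motive of the central fibre of a smooth Nakajima variety is a sum of motives $\one\tw k$. The same holds for the Borel--Moore motive of a geometric fibre of $p$, with each twist occurring finitely often.
\end{lem}

\begin{proof}
We recall the argument of \cite[\S7]{Na}, which allows loops. Let $\Gm$ scale all the arrows. The central fibre is filtered by affine bundles over the fixed components, which are smooth and projective. The diagonal of each component is the top Chern class of a bundle built from the tautological bundles. So the motive of each component is a sum of Tate motives, and the filtration splits by weights.

By Theorem \ref{local}, a fibre of $p$ is a stack of nilpotent representations. This includes geometric generic points, whose fields are abstractly isomorphic to $\CC$. The central fibre with framing $w$ is an open substack of a vector bundle over the non-rigidified version of this stack. The codimension of its complement tends to infinity with $w$. The second assertion follows.
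\end{proof}

In particular $h_*\one\tw{\frac12\dim X_k}$ is a semismall motive. Its realization contains the intersection complex of $U_k$. It also contains that of $M_H(kv_0)$, because the fibre over a stable sheaf $F$ is $\PP H^0(F)$, whose dimension is half the codimension of $M_H(kv_0)$. So both complexes have semismall lifts. We call the second lift $\mathsf{IC}_k$, and we define $\ih(M_H(kv_0))\tw{n_k}$ to be its push-forward to a point.

\section{Torsion of the fundamental class}\label{torsion}

Let $G=PGL_N$. A class in the equivariant Chow groups or homology of a $G$-scheme is \emph{torsion} if it is killed by a power of the augmentation ideal of $\CH^*(BG)=\QQ[c_2,\dots,c_N]$. We use the same word for tori.

Besides $\MM$ and $\UU$, we will use stacks of coherent systems $(F,V)$, where $V\subset H^0(F)$ and $H^2(F)=0$. They are presented as $[R/G]$ by frames of $H^0(F(aH))$, $a\gg0$. In all cases $R$ has an equivariant reduced perfect obstruction theory (see \cite{STV,Mo}). Its obstruction sheaf surjects onto the traceless part $\Ext^2(E,E)_0$, where $E$ is the underlying sheaf or complex. For coherent systems this uses $H^2(F)=0$. For $\MM$ and $\UU$ the virtual class is the fundamental class.

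\begin{prop}\label{vir}
In each of these cases, $[R]^{\rm vir}\in\CH^G_*(R)$ is torsion.
\end{prop}

\begin{proof}
Let $T\subset G$ be a maximal torus. Since $\CH^G_*(R)$ injects into $\CH^T_*(R)$, it is enough to show that the annihilator of $[R]^{\rm vir}$ in $\CH^*(BT)$ has no zero $\xi\ne0$ in the Lie algebra of $T$.

Let $T'$ be the smallest subtorus whose Lie algebra contains $\xi$. On each component of $R^{T'}$, the object $E$ splits into at least two weight spaces. The trace on one of them is a $T$-invariant cosection of the fixed part of the obstruction sheaf. It is Serre dual to a projector that is not a scalar, so it is surjective. Hence the $T$-equivariant virtual class of $R^{T'}$ is zero \cite{KL}.

Apply the virtual localization theorem \cite{GP} for $T'$, equivariantly with respect to $T$. It shows that $[R]^{\rm vir}$ is killed by a product of characters that are nontrivial on $T'$. None of these vanishes at $\xi$.
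\end{proof}

\begin{prop}\label{wall}
Let $R$ be a $G$-scheme that is projective over a $G$-scheme with a projective good quotient. Let $L_0$ and $L_1$ be relatively ample linearizations with no strictly semistable points, and let $Y_0$ and $Y_1$ be the two quotient stacks. Let $W$ be a variety with trivial action. For every torsion class $x\in\CH^G_*(R\times W)$ we have
\[
\int_{Y_0}x=\int_{Y_1}x\qquad\text{in }\CH_*(W).
\]
\end{prop}

\begin{proof}
We use a master space with flags, as in \cite{Th,Mo}. Linearize $\PP(L_0\oplus L_1)\times G/B$ by $\OO(1)\boxtimes\lambda$, where $\lambda$ is a small general ample class on $G/B$. A strictly semistable point would give a subtorus of a stabilizer on which the linearization is trivial. This imposes one of finitely many nontrivial affine linear conditions on $\lambda$, so it does not happen. The quotient is therefore a proper Deligne--Mumford stack $\mathcal Z$.

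The group $\Gm$ acts on $\mathcal Z$ by scaling $L_1$. Let $z$ be the equivariant parameter. Pull $x$ back to $\mathcal Z\times W$ and multiply it by the Euler class of $G/B$. By the localization theorem \cite[\S5.3]{Kr}, the result is, after inverting $z$, a unique sum of classes on the fixed components.

Two parts of the fixed locus are the divisors given by the $G/B$-bundles over $Y_0$ and $Y_1$. Their normal weights are opposite. On any other component, the action of $\Gm$ is compensated by a nonzero rational cocharacter of $G$. There $c_2$ restricts to a nonzero multiple of $z^2$ plus a nilpotent class, so it is invertible. Since $x$ is torsion, these components contribute zero.

The push-forward to $W$ is a polynomial in $z$. Its coefficient of $z^{-1}$ is $\pm N!\,\big(\int_{Y_0}x-\int_{Y_1}x\big)$, which must therefore vanish.
\end{proof}

\section{Torsion classes on toric quiver varieties}\label{toric}

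Consider a quiver without loops, with a set $I$ of $\ell$ vertices and $a_{ij}\ge1$ edges between any two distinct vertices. Take the dimension vector $(1,\dots,1)$, and put $Y_I=\mu^{-1}(0)$ and $T=\Gm^I/\Gm$. The ring $H^*(BT)$ is generated by the differences $u_i-u_j$ of the coordinate characters. By Theorem \ref{local}, $[Y_I/T]$ is the transversal model of our stacks at a polystable object with pairwise distinct factors.

Let $\Lambda\subset Y_I$ be the fibre over the origin of $Y_I/\!\!/T$. It consists of the representations with no nonzero oriented cycle. Its components $\Lambda_w$ are indexed by the words $w$ that use each vertex once. The component $\Lambda_w$ is the linear space where all nonzero arrows go from left to right in $w$.

Fix a vertex $\infty$. Let $Y^{\rm st}\subset Y_I$ be the set of representations generated at $\infty$. The quotient $Y^{\rm st}/T$ is a smooth quiver variety. The component $\Lambda_w$ meets $Y^{\rm st}$ exactly when $w$ starts with $\infty$.

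Let $I=I_1\sqcup I_2$, and let $N_+$ be the space of arrows from $I_1$ to $I_2$, of dimension $a$. Every term of $\mu$ is a product of two opposite arrows, so $Y_{I_1}\times Y_{I_2}\times N_+$ is a closed subset of $Y_I$. For equivariant Borel--Moore classes $x$ on $Y_{I_1}$ and $y$ on $Y_{I_2}$, let $x\cdot y$ be the push-forward of $x\times y\times[N_+]$. Put
\[
[x,y]=x\cdot y-(-1)^a\,y\cdot x.
\]
On the classes $[\Lambda_w]$, the product is concatenation of words.

\begin{prop}\label{abelian}
\begin{enumerate}
\item[(a)] A torsion class in $H^{BM}_T(Y_I)$ that vanishes on $Y^{\rm st}$ is zero.
\item[(b)] If $x$ and $y$ are torsion, so is $[x,y]$.
\item[(c)] The torsion classes in the image of $H^{BM}_T(\Lambda)\to H^{BM}_T(Y_I)$ form a space of dimension $(\ell-1)!$. It is spanned by the iterated commutators of the vertices. In particular it lies in the degree of the classes $[\Lambda_w]$.
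\end{enumerate}
\end{prop}

\begin{proof}
(a) Add the unstable Kirwan--Ness strata to $Y^{\rm st}$ one at a time. At each step we have an open set $Y'$ and a closed stratum $\Sigma\subset Y'$, attached to a nontrivial cocharacter $\lambda$. The stratum is a vector bundle over an open and closed subset $C$ of $(Y')^\lambda$, for the same reason as above.

Characters that are nontrivial on $\lambda$ are not zero divisors on $H_T^{BM}(\Sigma)\cong H_T^{BM}(C)$. By the localization theorem, push-forward from $\Sigma$ to $Y'$ is injective once these characters are inverted. So it is injective, and its image contains no nonzero torsion class. A torsion class that vanishes on $Y'\setminus\Sigma$ lies in this image, so it vanishes on $Y'$.

(b) Let $e$ be the Euler class of $N_+$. The space of opposite arrows has Euler class $(-1)^ae$. Both $e\,(x\cdot y)$ and $(-1)^ae\,(y\cdot x)$ equal the push-forward of $x\times y$ from $Y_{I_1}\times Y_{I_2}$. So $e$ kills $[x,y]$. So does a power of $u_i-u_j$, whenever $i$ and $j$ lie in the same part. These polynomials have no common zero in the Lie algebra of $T$ other than the origin.

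(c) By (a), the space in question injects into the image of the homology of the central fibre in $H^{BM}(Y^{\rm st}/T)$. The variety $Y^{\rm st}/T$ retracts onto its central fibre, which has half its dimension. So this image is spanned by the $(\ell-1)!$ components of that fibre. Their classes are independent, because the intersection form of a semismall map is definite \cite{dCM}.

By (b), each commutator $[\cdots[[\infty,i_2],i_3],\dots,i_\ell]$ is torsion. It contains exactly one word starting with $\infty$, namely $\infty\,i_2\cdots i_\ell$. These commutators therefore form a basis.
\end{proof}

If all the $a_{ij}$ are even, the bracket is the ordinary commutator. The space in (c) is then the multilinear part of the free Lie algebra on $I$.

\section{The motive of the moduli stack}\label{stack}

In this section $p$ is either $\MM\to M$ or $\UU\to U$, and $2d$ is the dimension of the stack. We put $\sH=p_*\omega\tw{-d}$. As usual, this is defined by replacing $[R/G]$ with Totaro's approximations. The morphisms from a fixed constructible motive to $\sH$ are computed on any sufficiently good approximation.

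\begin{prop}\label{pure}
There is an isomorphism $\sH\cong\bigoplus_{i\ge0}\sP_i\tw{-i}$ with all $\sP_i$ semismall.
\end{prop}

\begin{proof}
By Davison's purity theorem \cite[Theorem B]{Da}, the realization of $\sH$ is a sum $\bigoplus_{i\ge0}\mathcal P_i[-2i]$, where the $\mathcal P_i$ are semisimple perverse sheaves. We first show that they have semismall lifts.

For a preprojective algebra, \cite{DHS2} shows that each constituent is a summand of a convolution product of certain generators. These are the intersection complexes of the quiver varieties that contain simple representations, and sheaves attached to multiples of isotropic roots. Proper multiples of isotropic roots do not occur here. Moreover, only the distinguished factor can be rigid. By Theorem \ref{local}, each support is therefore the closure of a stratum of polystable objects with pairwise distinct factors.

At such a point the costalk is $H_T^{BM}(\Lambda)$, up to a shift. By Lemma \ref{tate} it is spanned by algebraic classes. So it is generated over $H^*(BT)$ by the classes of the linear spaces $\Lambda_w$, and the monodromy along the stratum acts through the permutations of the factors. Each simple constituent is thus a summand of the push-forward, under the direct sum map, of an external product of intersection complexes of spaces $M_H(kv_0)$ and $U_j$. These have semismall lifts by Section \ref{notation}. Let $\sP_i$ be the lift of $\mathcal P_i$.

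By Lemma \ref{tate} and Galois descent, the costalks of $\sH$ and of the $\sP_i$ are sums of twists $A\tw k$ of Artin motives. Realization is fully faithful on such sums. Let $N$ be a simple summand of $\sP_i\tw{-i}$. At the generic point of its support, the inclusion of its realization into that of $\sH$ lifts to a morphism of motives. This morphism spreads to an open set, and it extends to $N\to\sH$ by weights.

The sum of these morphisms induces an isomorphism on perverse cohomology. So its realization is an isomorphism. It is then an isomorphism on every costalk, and hence an isomorphism.
\end{proof}

The classes $c_j$ act by morphisms $\sH\to\sH\tw j$, and so they act on $\bigoplus\mathcal P_i$. Let $\mathcal B\subset\bigoplus\mathcal P_i$ be the torsion subobject.

We compute $\mathcal B$ at a general point $y$ of a support. On a transversal slice, the summands supported at $y$ make up the image of the costalk in the stalk. By Theorem \ref{local} and the conical structure of $Y_I$, this is the image of $H_T^{BM}(\Lambda)\to H_T^{BM}(Y_I)$. The ring $H^*(BT)$ is finite over $H^*(BG)$, so the two notions of torsion agree. Proposition \ref{abelian}(c) now shows that $\mathcal B\subset\mathcal P_0$, and that $\mathcal B$ is spanned at $y$ by the iterated commutators.

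Let $\sB\subset\sP_0$ be the lift of $\mathcal B$. When we need to name the stack we write $\sH_\MM$, $\sB_\MM$ or $\sH_\UU$, $\sB_\UU$. For $\MM$ all the $a_{ij}$ are multiples of $v_0^2$, so they are even. Lemma \ref{semismall} therefore gives
\begin{equation}\label{lie}
\sB_\MM\cong\Lie\Big(\bigoplus_k\mathsf{IC}_k\Big)_m,
\end{equation}
where the tensor product is convolution along the direct sum map.

\begin{prop}\label{key}
Every torsion morphism $x:N\to\sH$ from a constructible motive factors through the summand $\sB$.
\end{prop}

\begin{proof}
Choose $k$ such that $\Theta x=0$, where
\[
\Theta=(c_j^k)_j:\sH\longrightarrow\bigoplus_j\sH\tw{jk}.
\]
Write $\sP_0=\sB\oplus\sP_0'$. The morphism $x$ lands in $\sB\oplus\sH'$, where $\sH'=\sP'_0\oplus\bigoplus_{1\le i\le i_0}\sP_i\tw{-i}$ for some $i_0$.

By Lemma \ref{semismall}, a morphism between sums of twisted semismall motives is triangular with respect to the twists. Its diagonal part is determined by its action on perverse cohomology. The kernel of $\Theta$ on perverse cohomology is $\mathcal B$. So the diagonal part of $\Theta|_{\sH'}$ is split injective. By triangularity, $\Theta|_{\sH'}$ has a left inverse $\Psi$.

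We claim that $\Psi\Theta|_\sB=0$. Its components in $\sP_i\tw{-i}$, for $i>0$, vanish by Lemma \ref{semismall}. Its component in $\sP'_0$ has zero realization, so it vanishes too. Writing $x=(b,x')$, we get $0=\Psi\Theta x=x'$.
\end{proof}

\section{Statement of the main theorem}\label{statement}

Let $\mathcal F$ be the universal sheaf, and put
\[
\kappa=\operatorname{ch}(\mathcal F)\exp\big(-c_1(R\Gamma(\mathcal F))/\rho\big).
\]
This is a Chow cohomology class on $\MM\times S$. Let $\kappa^{(i)}$ be its pull-back to $\MM\times S^k$ through the $i$th factor. The homogeneous parts of the products $\kappa^{(1)}\cdots\kappa^{(k)}$ define morphisms from twists of $\h(S^k)$ to the cohomological motive of $\MM$.

Let $\sD$ be a large finite sum of such twists, and let $\tau$ be the resulting morphism from $\sD$. A morphism is \emph{tautological} if it factors through $\tau$, up to a twist, for some such $\sD$. By Grothendieck--Riemann--Roch, this includes all polynomials in the Chern classes of complexes obtained from $\mathcal F$ by tensor operations and push-forward along $S$. The same definitions apply to $\UU$ and to smooth moduli spaces.

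Let $\bb$ be the push-forward of $\sB_\MM$ to a point. By \eqref{lie}, it is the left-hand side of Theorem \ref{intro}(i). The class $\tau\cap[\MM]$ is torsion by Proposition \ref{vir}. By Proposition \ref{key} it defines a morphism
\[
\pi:\sD\tw n\longrightarrow\bb .
\]

\begin{defin}
A \emph{partner} of $(S,v)$ consists of a projective K3 surface $S'$ and a primitive Mukai vector $v'=(r,\beta',s)$. We require that $S'$ be isogenous to $S$, that $\beta'^2=\beta^2$, and that $\beta'$ lie in the positive cone.
\end{defin}

Partners exist. Choose a primitive vector $\beta'$ of square $\beta^2$ in the K3 lattice. By Witt's theorem, some isometry from $H^2(S,\QQ)$ to the rational K3 lattice sends $\beta$ to $\beta'$. By surjectivity of the period map, the transported Hodge structure is that of a K3 surface $S'$. This surface is projective because $\beta'^2>0$. We change the sign of $\beta'$ if necessary.

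For a partner and a generic polarization $H'$, the space $M'=M_{H'}(v')$ is smooth and projective of dimension $2n$ \cite{Yo}.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] For $\sD$ large, $\pi$ is a split epimorphism of Chow motives.
\item[(ii)] For every partner of $(S,v)$, one has $\bb\cong\h(M')\tw n$.
\end{enumerate}
\end{theorem}

Part (i) extends to singular moduli spaces the following theorem of Markman, which we use in the proof.

\begin{theorem}[\cite{Ma,MZ}]\label{markman}
Let $Y$ be a quasi-projective moduli space of stable objects on a K3 surface. The class of the diagonal in $\CH^*(Y\times Y)$ is the Chern class of degree $\dim Y$ of $-R\!\Hom(\mathcal E_1,\mathcal E_2)$, where $\mathcal E_1$ and $\mathcal E_2$ are the universal objects on the two factors.
\end{theorem}

If $Y$ is not a fine moduli space, this is read on the associated gerbe. Hence the natural map from the compactly supported motive of $Y$ to its cohomological motive is tautological. In particular, for $M'$ the tautological morphism $\pi':\sD'\to\h(M')$ is a split epimorphism, as observed in \cite{Bu}.

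\section{Proof of the main theorem}\label{proof}

\subsection{First step}
We prove Theorem \ref{main}(i). Let $q:\PP\to\MM$ be the projective bundle with fibre $\PP H^0(F)$. A nonzero section of $F$ defines a non-split extension
\[
F\longrightarrow E\longrightarrow\OO_S[1].
\]
This identifies $\PP$ with a closed substack of $\UU^\circ$, the open substack of $\UU$ where $\Hom(\OO_S[1],E)=0$. It is the locus where $\Hom(E,\OO_S[1])\ne0$.

On $\UU^\circ$ the complex $R\!\Hom(E,\OO_S[1])$ has amplitude $[0,1]$. Along $\PP$ its cohomology has ranks $1$ and $\rho-1$. So $\PP$ is locally cut out by $\rho-1$ equations. It has codimension $\rho-1$ and $\UU$ is Cohen--Macaulay, so the embedding is regular. By Serre duality, its normal bundle is the relative cotangent bundle $\Omega_q$.

The intersection $P=\PP\cap X$ parametrizes the pairs whose section lies in no proper subsheaf with the same reduced Hilbert polynomial. It is projective, and it is a GIT quotient of the projective bundle.

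Put $d=n+\rho-1$, and regard motives on $M$ as motives on $U$. We have three morphisms over $U$:
\[
e:\sH_\MM\to h_*\one_X\tw d,\qquad
g:\sH_\UU\to h_*\one_X\tw d,\qquad
f:\sH_\UU\to\sH_\MM .
\]
The morphism $e$ is pull-back to $P$ followed by push-forward to $X$. The morphism $g$ is restriction to the open substack $X$. The morphism $f$ is the Gysin map to $\PP$ followed by $q_*$.

By Proposition \ref{abelian}(a), the realization of $g|_{\sB_\UU}$ is injective. So $g|_{\sB_\UU}$ has a left inverse $g'$.

\begin{lem}\label{hecke}
The composite $fg'e:\sB_\MM\to\sH_\MM$ is $(-1)^{\rho-1}\rho$ times the inclusion.
\end{lem}

\begin{proof}
By Lemma \ref{semismall}, we may check this on realizations, at a general point $y$ of each support. There an element $b$ of $\mathcal B_\MM$ is a combination of components of the fibre $p^{-1}(y)$, given by a Lie polynomial in the stable factors of $y$.

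The quiver of $y\oplus\OO_S[1]$ has one more vertex $\infty$. Consider the cycle $[\infty,b]=\infty\cdot b\pm b\cdot\infty$. It belongs to $\mathcal B_\UU$ by Proposition \ref{abelian}(b). The objects in the support of $b\cdot\infty$ contain $\OO_S[1]$, so this term vanishes on $\UU^\circ$. On $\UU^\circ$, the term $\infty\cdot b$ is the push-forward of $q^*b$.

It follows that $g[\infty,b]=e(b)$, so $g'e(b)=[\infty,b]$. The self-intersection formula gives
\[
f[\infty,b]=q_*\big(c_{\rho-1}(\Omega_q)\cap q^*b\big)=(-1)^{\rho-1}\rho\,b.\qedhere
\]
\end{proof}

We now push everything forward to a point, and we omit the Tate twists. Since $M$ is projective, the morphism $e$ from $\bb$ to the cohomological motive of $X$ factors through the compactly supported motive. By Theorem \ref{markman} it is tautological. Tautological classes are defined on all of $\UU$, so
\[
e=g\circ t,\qquad t=\tau_\UU\cap[\UU],
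\]
for some tautological morphism $\tau_\UU$ with source $\bb$.

The morphism $t$ is torsion by Proposition \ref{vir}. By Proposition \ref{key} it factors through $\sB_\UU$. Hence $t=g'e$, and Lemma \ref{hecke} shows that $ft$ is a nonzero multiple of the identity of $\bb$.

On the other hand, $ft=q_*(\tau_\UU|_\PP\cap[\PP])$. On $\PP\times S$, the class of $E$ is $[F]-[\OO_\PP(-1)]$, up to a twist by a line bundle. So $\tau_\UU|_\PP$ is a polynomial in the hyperplane class with tautological coefficients. By the projective bundle formula, $ft$ is the cap product of a tautological morphism with $[\MM]$. Thus the identity of $\bb$ factors through $\pi$. This proves Theorem \ref{main}(i).

\subsection{The integration pairing}
For a Chow cohomology class $\gamma$ on $\MM\times S^k$, put
\[
I_v(\gamma)=\frac1\rho\int_Pc_{\rho-1}(T_q)\,\gamma\ \in\CH^*(S^k).
\]
Apply $I_v$ to the product of two copies of $\tau$. This gives a morphism $\Phi_v:\sD\tw n\to(\sD\tw n)^\vee$.

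\begin{lem}\label{pairing}
One has $\Phi_v=\pi^\vee\circ\varepsilon\circ\pi$, where $\varepsilon:\bb\to\bb^\vee$ is an isomorphism.
\end{lem}

\begin{proof}
The motive $h_*\one_X\tw d$ is self-dual over $U$. So $e^\vee e$ maps $\sB_\MM$ to its dual. On each stratum, its realization is the pull-back by $e$ of the intersection form on the components of a fibre of $h$. This form is definite \cite{dCM}, and $e$ is injective on $\mathcal B_\MM$ by Lemma \ref{hecke}. By Lemma \ref{semismall}, $e^\vee e$ is an isomorphism.

Now $e\pi$ is the push-forward of $\tau\cap[P]$ to $X$. The normal bundle of $P$ in $X$ is $\Omega_q$. The self-intersection formula gives $\pi^\vee e^\vee e\,\pi=(-1)^{\rho-1}\rho\,\Phi_v$.
\end{proof}

For a partner, put $I_{v'}(\gamma)=\int_{M'}\gamma$ and define $\Phi_{v'}$ in the same way. By Poincar\'e duality, $\Phi_{v'}=\pi'^\vee\circ\pi'$. It remains to compare $\Phi_v$ with $\Phi_{v'}$.

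\subsection{From semistable sheaves to the Hilbert scheme}

\begin{prop}\label{universal}
The homogeneous parts of the classes $I_v(\kappa^{(1)}\cdots\kappa^{(k)})$ are polynomials in the diagonals of $S^k$ and the pull-backs of $\beta$ and $c_2(S)$. These polynomials depend only on $r$, $s$ and $\beta^2$. The same polynomials compute $I_{v'}$ on $S'$.
\end{prop}

\begin{proof}
We treat $v$ and $v'$ together, using the notation of $v$. Consider coherent systems $(F,V)$, where $F$ is torsion free with vector $v$ and $V\subset H^0(F)$ has dimension $r-1$. Let $P_F$ be the Hilbert polynomial of $F$. For a polynomial $\delta\ge0$, stability is defined by comparing the polynomials
\[
\frac{P_{F'}+\delta\dim V'}{\operatorname{rk}F'}
\]
of the subsystems $(F',V')$. The $\delta$-semistable systems form a quotient stack with a projective good quotient \cite{LP,He}.

Put $\delta_{\max}=P_F-rP_\OO$, which has positive leading coefficient. For $0\le\delta\le\delta_{\max}$ the sheaves that occur form a bounded family. So this range contains finitely many critical values, and stability is constant between them. Since $r$ and $r-1$ are coprime, semistability equals stability at a non-critical value. We then write $Y_\delta$ for the moduli space.

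For $\delta<\delta_{\max}$, a semistable system has $H^2(F)=0$. Indeed, the image of a nonzero map $F\to\OO_S$ would be a quotient system with polynomial at most $P_\OO+\delta$, and this would destabilize. So Proposition \ref{vir} applies.

Let $\eta$ be the Chern class of degree $(r-1)(\rho-r+1)$ of $V^\vee\otimes(R\Gamma(F)-V)$. For a homogeneous part $\gamma$ of $\kappa^{(1)}\cdots\kappa^{(k)}$, put
\[
J_\delta(\gamma)=\binom{\rho}{r-1}^{-1}\int_{[Y_\delta]^{\rm vir}}\eta\,\gamma .
\]

\emph{For small $\delta>0$, $J_\delta$ equals $I_v$, respectively $I_{v'}$.} For $v'$, the space $Y_\delta$ is the virtual Grassmann bundle over $M'$ of the complex $R\Gamma(F)$, which has rank $\rho$. The class $\eta$ has degree $\binom\rho{r-1}$ on its fibres, and the claim follows.

For $v$, take the fibre product over $\MM$ of $\PP$ and the Grassmann bundle of $H^0(F)$. Polarize it with a large weight on one factor or on the other. The two GIT quotients are a Grassmann bundle over $P$ and a projective bundle over $Y_\delta$. The class $c_{\rho-1}(T_q)\,\eta\,\gamma$, capped with the pull-back of $[\MM]$, is torsion. Proposition \ref{wall} gives the claim.

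\emph{$J_\delta$ does not depend on $\delta$ for $0<\delta<\delta_{\max}$.} Let $\delta$ be critical. Consider the line bundle $(\det V)^r\otimes(\det F_x)^{1-r}$ on the stack of $\delta$-semistable systems, where $F_x$ is the derived fibre at a point of $S$. By the Hilbert--Mumford criterion, the spaces $Y_{\delta\pm\epsilon}$ are the GIT quotients for this line bundle and its inverse. Propositions \ref{vir} and \ref{wall} give the claim.

\emph{The last chamber.} Let $\delta$ be slightly smaller than $\delta_{\max}$. A $\delta$-stable system is $\delta_{\max}$-semistable. Let $F'$ be the saturation of the image of $V\otimes\OO_S$, and let $r'\le r-1$ be its rank. It contains $\OO_S^{r'}$, and semistability gives
\[
P_{F'}+(r-1)\delta_{\max}\le r'(P_\OO+\delta_{\max}).
\]
This forces $r'=r-1$ and $F'=V\otimes\OO_S$. So we have an extension
\[
0\to V\otimes\OO_S\to F\to Q\to0,\qquad Q=I_W(\beta),
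\]
where $W$ has length $l=\beta^2/2+r-s$.

Conversely, such an extension is $\delta_{\max}$-semistable, with stable factors $(\OO_S,\CC)$ and $(Q,0)$. It is $\delta$-stable exactly when it has no quotient $(\OO_S,\CC)$, that is, when $V^\vee\to\Ext^1(Q,\OO_S)$ is injective. Hence $Y_\delta$ is the virtual Grassmann bundle over $S^{[l]}$ of the two-term complex $R\!\Hom(Q,\OO_S)[1]$.

This description gives $Y_\delta$ a second obstruction theory. The two virtual tangent complexes have the same class in $K$-theory, because
\[
R\!\Hom(F,F)=R\!\Hom(Q,Q)+R\!\Hom(Q,V\otimes\OO_S)+R\!\Hom(V\otimes\OO_S,F).
\]
By Siebert's formula \cite{Si}, the two virtual classes agree.

Now push forward along the Grassmann bundle. We find that $J_\delta(\gamma)$ is the integral over $S^{[l]}$ of a universal expression in $\beta$, the Todd class of $S$ and the Chern character of the universal ideal sheaf. The recursion of Ellingsrud, G\"ottsche and Lehn \cite{EGL}, which is valid in Chow groups \cite[\S2]{Vo}, turns this into a universal polynomial of the required form.
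\end{proof}

\subsection{Passing to the partner}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Fu and Vial \cite{FV}, building on Huybrechts \cite{Hu}, proved that isogenous K3 surfaces have isomorphic motives as Frobenius algebras. That is, there is an isomorphism of algebras $\Gamma:\h(S)\to\h(S')$ whose inverse is its transpose. It maps divisors to divisors and $c_2(S)$ to $c_2(S')$.

By the Beauville--Voisin relations \cite{BV}, every isometry of $\NS(S')_\QQ$, extended by the identity, is an automorphism of the Frobenius algebra $\h(S')$. By Witt's theorem, we may therefore assume that $\Gamma(\beta)=\beta'$.

The tensor powers of $\Gamma$ respect products and diagonals. By Proposition \ref{universal}, they identify $\sD$ with $\sD'$ and $\Phi_v$ with $\Phi_{v'}$.

By Theorem \ref{main}(i) and Lemma \ref{pairing}, $\Phi_v$ is a split epimorphism onto $\bb$ followed by a split monomorphism. By Theorem \ref{markman}, the same holds for $\Phi_{v'}$ with $\h(M')\tw n$ in place of $\bb$. The middle object of such a factorization is unique up to isomorphism.
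\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
Part (i) is Theorem \ref{main}(ii) together with \eqref{lie}.

For (ii), the non-rigidified stack is a $\Gm$-gerbe over $\MM$. Its Borel--Moore motive over $M$ is $\bigoplus_{i\ge0}\sH_\MM\tw{n-1-i}$. By Proposition \ref{pure} and Lemma \ref{semismall}, this motive is determined by its realization.

Let $\mathcal B_k$ be the part of degree $k$ of the free Lie algebra on the intersection complexes. The Poincar\'e--Birkhoff--Witt theorem of \cite{DHS1,DHS2} says that the realization of $\bigoplus_{i\ge0}\sH_\MM\tw{-i}$ is
\[
\Sym\Big(\bigoplus_k\bigoplus_{i\ge0}\mathcal B_k[-2i]\Big)_m .
\]
So the same formula holds for the semismall lifts. Push forward to a point and apply (i).

For (iii), let $D\in\NS(S)_\QQ$ be a nonzero isotropic class. By the Hodge index theorem we may scale it so that $D\cdot\beta=s+1$. The classes $\beta$ and $D$ span a nondegenerate even lattice of rank two. Embed it primitively in the K3 lattice, and extend the embedding by Witt's theorem. As in Section \ref{statement}, we obtain a partner $(S',v')$ on which $D$ becomes an integral divisor $D'$.

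Twisting by $-D'$ sends $v'$ to $(r,\beta'-rD',-1)$. The reflection in $\OO_{S'}$ sends this to a vector of rank one. By \cite[Theorem 1.1]{BM2}, $M'$ is birational to $S'^{[n]}$. Birational hyperk\"ahler varieties have isomorphic Chow motives \cite{Ri}. Finally, $\h(S'^{[n]})\cong\h(S^{[n]})$, because the motive of a Hilbert scheme is a sum of twisted products of symmetric powers of the motive of the surface \cite{dCM2}.
\end{proof}

\end{document}
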